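\documentclass[a4paper,11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}

\begin{document}
\title{Sections, Futaki invariants and cscK metrics on blown-up ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine which blow-ups of minimal surfaces at distinct points, and which toric surfaces, carry a constant scalar curvature K\"ahler metric in some K\"ahler class.
Both answers come from a necessary and sufficient condition on self-intersections of sections, proved for a class of ruled surfaces which allows infinitely near points.
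We also find a rational surface without holomorphic vector fields which is K-unstable for every polarization.
\end{abstract}

\section{Introduction}

Our subject is the question of which compact complex surfaces carry a K\"ahler metric of constant scalar curvature (cscK for short), the K\"ahler class being left free.
A K\"ahler surface of non-negative Kodaira dimension always does \cite{JSS,SD,AP}, and the projectivization of a rank two bundle over a curve does exactly when the bundle is polystable \cite{AT}.
Apart from $\PP^2$, this leaves the blown-up ruled surfaces.

A \emph{ruling} of a surface $X$ is a holomorphic map $f : X \to C$ onto a smooth curve, with general fibre $\PP^1$.
A \emph{model} of $f$ is a $\PP^1$-bundle $Y \to C$ obtained from $X$ by blowing down components of fibres. There are finitely many of them.
For a section $\Sigma$ of $f$, with image $\Sigma_Y$ in $Y$, we put
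\begin{equation*}
\sigma(\Sigma) = \max_Y \Sigma_Y^2 .
\end{equation*}
Each singular fibre is a tree of rational curves, and we call $f$ \emph{tame} if all the ends of these trees have multiplicity one.
This holds for blow-ups of $\PP^1$-bundles at distinct points, for toric surfaces, and for the resolutions of ruled orbifolds studied in \cite{RS1,RS2}.
Finally, $dP_6$ denotes the blow-up of $\PP^2$ at three non-collinear points.

\begin{thm}\label{main}
Let $f : X \to C$ be a tame ruling over a curve of genus $g$.
Suppose that $f$ has a singular fibre, and at least two if $g=0$.
Then the following are equivalent:
\begin{enumerate}
\item some K\"ahler class of $X$ contains a cscK metric;
\item $X$ has a cscK metric of positive scalar curvature;
\item $\sigma(\Sigma)>0$ for every section $\Sigma$ of $f$.
\end{enumerate}
If $g \geq 2$, these conditions hold if and only if $X$ has a scalar-flat K\"ahler metric.
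If $g=0$, they hold if and only if $\Aut^0(X)$ is reductive, and also if and only if $X$ is $dP_6$ or an iterated blow-up of it.
\end{thm}

The implication $3 \implies 2$ is contained in Theorems \ref{exgenus} and \ref{exrational} and does not need tameness. The implication $1 \implies 3$ comes from Theorem \ref{nonex} and Proposition \ref{unipotent}.

For a fixed polarization, existence is now known to be equivalent to uniform versions of K-stability \cite{BJ,Tr}, though not to K-polystability itself \cite{Liu}.
Those conditions involve infinitely many degenerations, and they would have to be examined class by class.
Condition 3 needs to be checked on one section at most. Indeed, some model has only sections of odd self-intersection, and at most one of these is negative.
The problem of finding effective conditions on the blown-up points, pursued for adiabatic classes by Arezzo--Della Vedova--Mazzieri \cite{ADVM}, then has the following answer on surfaces.

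\begin{cor}\label{points}
Let $X$ be the blow-up of a surface $Y$ at a non-empty finite set $S$.
\begin{enumerate}
\item If $Y=\PP^2$, then $X$ has a cscK metric if and only if $S$ is not contained in a line.
\item If $Y=\PP^1\times\PP^1$, then $X$ has a cscK metric if and only if $S$ is not contained in a fibre of either projection.
\item If $f : Y \to C$ is any other $\PP^1$-bundle, then $X$ has a cscK metric if and only if $\Sigma^2 + \# f(S \setminus \Sigma) > 0$ for every section $\Sigma$ of $Y$.
\end{enumerate}
\end{cor}

Similarly, a smooth compact toric surface has a cscK metric if and only if its automorphism group is reductive (Corollary \ref{toric}).
For arbitrary rational surfaces reductivity is not enough: Theorem \ref{example} gives one with no holomorphic vector fields and no extremal metric in any class.

Many examples were known.
LeBrun \cite{LeBrun} and LeBrun--Singer \cite{LSin} treated scalar-flat metrics on surfaces with a $\CC^*$-action and on their small deformations, and the latter paper proposed that parabolic stability should govern the general case.
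Kim--LeBrun--Pontecorvo \cite{KLP} showed that every ruled surface has a scalar-flat blow-up.
The results closest to ours are those of Rollin--Singer \cite{RS1,RS2}, who obtained cscK metrics on the iterated blow-ups encoded by polystable parabolic structures, and those of Arezzo--Pacard \cite{AP2} on balanced sets of points.
The converse statements of Stoppa \cite{St}, Rollin \cite{Rollin} and \cite{ADVM} concern classes near special boundary points of the K\"ahler cone.

To exclude a surface altogether one has to control the whole cone.
The main step of this paper is to do so for the Donaldson--Futaki invariant of the filtration by order of vanishing along a section (Theorem \ref{futaki} and Proposition \ref{bound}).
On $\PP^1$-bundles this degeneration was used by Ross--Thomas \cite{RT}, and Sha \cite{Sha} has used degenerations along the Harder--Narasimhan section on blow-ups in the study of positive scalar curvature.
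The invariant itself is a case of the $\beta$-invariant of Dervan--Legendre \cite{DL}.
What is new is its sign, which we obtain by treating each singular fibre as an electrical network.
For existence we combine the blow-up theorem of Boucksom--Jonsson--Trusiani \cite{BJT} with the deformation theorem of LeBrun--Simanca \cite{LSim}, following the idea of \cite{LSin,KLP} of deforming from a surface with symmetries.

Every ruling with a singular fibre falls under at least one of the following cases:
\begin{enumerate}
\item some model comes from a stable bundle;
\item some section has self-intersections $-1$, $0$, $1$ on three consecutive models;
\item some section has non-positive self-intersection on every model.
\end{enumerate}
In Section \ref{sec:csck} the first two lead to existence and the third to non-existence.
The classification is not complete outside the hypotheses of Theorem \ref{main}.
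For rulings which are not tame our sufficient condition and our obstruction leave a gap, and an example at the end of the paper shows that tameness cannot simply be dropped.

\section{The Futaki invariant of a section}

Let $f : X \to C$ be a ruling over a curve of genus $g$, and put $\chi = 2-2g$.
We write $F$ for the class of a fibre, $F_1,\dots,F_n$ for the singular fibres, and $m_E$ for the multiplicity of a component $E$. A component is \emph{reduced} if $m_E=1$.
We use the following standard facts \cite{BHPV,Artin}.
\begin{itemize}
\item A singular fibre arises from a smooth one by successive blow-ups, centred either at a \emph{node} or at a \emph{free point}, that is, a point lying on one component only. The new multiplicity is the sum of those of the components through the centre.
\item Given a reduced component of a fibre, all the others can be blown down. Thus a model amounts to the choice of a reduced component in each $F_j$.
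\item A proper subset of the components of a fibre is negative definite, and it can be contracted to rational singularities on a projective surface.
\end{itemize}
A section $\Sigma$ meets a single component $E_j^0$ of $F_j$, which is reduced.
We denote by $\pi : X \to Y_0$ the model which keeps these components. The map $\pi$ is an isomorphism near $\Sigma$.

\subsection{Changing the model}

\begin{lem}\label{chain}
Any two models are joined by a chain of models in which consecutive members differ by an elementary transformation.
If the model $Y'$ is the elementary transform of the model $Y$ at $p$, then $X \to Y$ factors through the blow-up of $p$, and $\Sigma_{Y'}^2 - \Sigma_Y^2$ equals $-1$ if $p \in \Sigma_Y$ and $1$ otherwise.
\end{lem}
\begin{proof}
In a factorization of $\pi$, a reduced component $E' \neq E_j^0$ is created by blowing up a free point of an earlier reduced component $E$.
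This point corresponds to a point of any model keeping $E$, and keeping $E'$ in place of $E$ is the elementary transformation there.
Hence every model is joined to $Y_0$.
Next, the rational map from $Y$ to $Y'$ is undefined at $p$, while $X \to Y'$ is a morphism. So $X \to Y$ is not an isomorphism over $p$, and it factors as stated.
The last formula is classical.
\end{proof}

\begin{lem}\label{cases}
Suppose that $n \geq 1$ and that $\sigma(\Sigma)>0$ for every section.
Then either some model is the projectivization of a stable bundle, or there are a model $Y$, a section with $\Sigma_Y^2=0$, and points $q \in \Sigma_Y$ and $p \notin \Sigma_Y$, such that $X \to Y$ factors through the blow-up of $p$ and $q$.
\end{lem}
\begin{proof}
The self-intersections of the sections of a $\PP^1$-bundle all have the same parity, and an elementary transformation changes it.
So there is a model on which they are odd.
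If they are all positive, the underlying bundle is stable.
Otherwise some section is negative on this model and positive on another.
Along a chain joining the two, its self-intersection takes the values $-1,0,1$ on three consecutive models.
Let $Y$ be the middle one and apply Lemma \ref{chain}.
\end{proof}

\subsection{A path of nef divisors}

From now on we fix a section $\Sigma$.
A set $\cN$ of components of singular fibres is \emph{admissible} if it does not contain a whole fibre.
By negative definiteness there is a unique $\mathbf Q$-divisor
\begin{equation*}
\Sigma_\cN = \Sigma + \sum_{E \in \cN} m_E\, u(E)\, E
\end{equation*}
orthogonal to every $E \in \cN$, and its coefficients are non-negative. We put $u(E)=0$ for $E \notin \cN$.
The numbers
\begin{equation*}
\nu(E) = m_E\, \Sigma_\cN \cdot E
\end{equation*}
are non-negative and vanish on $\cN$.
Since $\Sigma_\cN \cdot F = 1$, they form a probability measure on the components of each $F_j$.
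Define $\alpha(E)$ by $K_X = \pi^* K_{Y_0} + \sum_E m_E\, \alpha(E) E$, and put
\begin{equation*}
\ell_j(\cN) = u(E_j^0), \qquad \alpha_j(\cN) = \sum_{E \subset F_j} \nu(E)\alpha(E).
\end{equation*}
These two numbers depend only on the components of $F_j$ which lie in $\cN$.
The divisor $\pi_*\Sigma_\cN$ is numerically $\Sigma_{Y_0} + \sum_j \ell_j(\cN) F$. Adjunction on $Y_0$ then gives the second of the formulae
\begin{equation}\label{numbers}
\begin{split}
\Sigma_\cN^2 &= \Sigma \cdot \Sigma_\cN = \Sigma^2 + \sum_j \ell_j(\cN), \\
K_X \cdot \Sigma_\cN &= -\chi - \Sigma^2 + \sum_j \big(\alpha_j(\cN) - 2\ell_j(\cN)\big).
\end{split}
\end{equation}
If $\cN \subset \cN'$, then $\Sigma_\cN^2 = \Sigma_{\cN'}^2 + (\Sigma_{\cN'} - \Sigma_\cN)^2 \leq \Sigma_{\cN'}^2$.
For the rest of this section we assume that
\begin{equation}\label{negative}
\Sigma_\cN^2 \leq 0 \quad \text{for every admissible } \cN.
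\end{equation}

Let $L$ be an ample $\mathbf Q$-divisor with $L \cdot F = 1$.
We define $P_x$ for $0 \leq x \leq 1$ by
\begin{equation*}
P_0 = L, \qquad \frac{dP_x}{dx} = -\Sigma_{\cN_x},
\end{equation*}
where, for $x<1$, $\cN_x$ is the set of components $E$ with $P_x \cdot E = 0$.
In other words, we move along a straight line until a new component reaches degree zero, add it to $\cN_x$, and continue.
The set $\cN_x$ is admissible because $P_x \cdot F = 1-x > 0$.
It increases with $x$ and changes at finitely many rational values, so $P_x$ is piecewise affine.
We let $\cN_1$ be the last of these sets, and put
\begin{equation*}
a(x) = P_x \cdot \Sigma, \qquad r(x) = -\Sigma_{\cN_x}^2, \qquad \Delta(x) = \sum_j \big(\alpha_j(\cN_x) - \ell_j(\cN_x)\big).
\end{equation*}
Then $a' = r$, and $r$ is non-negative and non-increasing. Hence $a$ is positive, non-decreasing and concave.

\begin{lem}\label{zariski}
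For rational $x \in [0,1]$, the divisor $P_x$ is the positive part of the Zariski decomposition of $L - x\Sigma$, and it is semiample. Moreover
\begin{equation}\label{degrees}
P_x^2 = 2\int_x^1 a, \qquad -K_X \cdot P_x = a(1) + a(x) + \int_x^1 (\chi - \Delta).
\end{equation}
\end{lem}
\begin{proof}
The divisor $P_1$ has non-negative degree on all components of fibres and degree zero on $F$.
So it is orthogonal to all of them, and it is numerically equivalent to $a(1)F$.
Since $P_x$ is orthogonal to $\cN_x$, we have $(P_x^2)' = -2a$. By \eqref{numbers}, $(-K_X \cdot P_x)' = r - \chi + \Delta$.
Integrating from $x=1$ gives \eqref{degrees}.

For $x<1$, the divisor $P_x$ is numerically the sum of $a(1)F$ and an effective divisor supported on $\Sigma$ and on fibres.
As $a>0$, it has positive degree on every irreducible curve not in $\cN_x$. Also $P_x^2>0$.
The difference $L - x\Sigma - P_x$ is effective and supported on $\cN_x$, which gives the first assertion.
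Contracting $\cN_x$ produces rational singularities, so a multiple of $P_x$ descends to the contracted surface \cite{Artin}, where it is ample by Nakai's criterion.
Finally, a multiple of $P_1$ is the pull-back of a divisor of positive degree on $C$.
\end{proof}

\subsection{The Futaki invariant}

Consider a test configuration for $(X,L)$, and let $w_k$ be its total weight on $H^0(kL)$, for $k$ large and divisible.
As in \cite{BHJ}, its Donaldson--Futaki invariant is defined by
\begin{equation*}
\frac{w_k}{k\,h^0(kL)} = \mathrm{const} - \frac{\DF}{2k} + O(k^{-2}).
\end{equation*}
The pair $(X,L)$ is K-unstable if $\DF<0$ for some test configuration.

\begin{thm}\label{futaki}
Assume \eqref{negative}. The filtration of the spaces $H^0(kL)$ by order of vanishing along $\Sigma$ defines a test configuration, with weights between $0$ and $k$, for which
\begin{equation}\label{formula}
-\frac{L^2}{2} \DF \;\geq\; \frac12 \int_0^1 r - \int_0^1 \Big(x - \frac12\Big) \Delta \, dx - \kappa \Big( a(0) + a(1) + \chi - \int_0^1 \Delta \Big),
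\end{equation}
where $\kappa = (L^2)^{-1} \int_0^1 x(1-x)\, r \, dx$.
\end{thm}
\begin{proof}
Let $k$ run over the non-negative integers for which $kL$ is integral, and consider the ring $R = \bigoplus_k \bigoplus_{i \geq 0} H^0(kL - i\Sigma)$.
The summands with $i>k$ vanish, since the degree on $F$ is negative.
For $i \leq k$, Lemma \ref{zariski} gives $H^0(kL - i\Sigma) = H^0(\lfloor kP_{i/k} \rfloor)$.

Take an interval $[x',x'']$ with rational ends on which $P_x$ is affine.
The part of $R$ with $i/k \in [x',x'']$ has a Veronese subalgebra of finite index of the form $\bigoplus_{v,w \geq 0} H^0(vD' + wD'')$, where $D'$ and $D''$ are base point free multiples of $P_{x'}$ and $P_{x''}$.
This subalgebra is finitely generated \cite{Zariski}.
A graded domain with a finitely generated Veronese subalgebra of finite index is itself finitely generated.
Hence $R$ is finitely generated, and the filtration defines a test configuration \cite[Proposition 2.15]{BHJ}, with
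\begin{equation*}
w_k = \sum_{i=1}^k h^0(kL - i\Sigma).
\end{equation*}

Put $b(x) = -K_X \cdot P_x$.
We have $\lfloor kP_{i/k} \rfloor = kP_{i/k} - \Theta$, where $\Theta$ has coefficients in $[0,1)$ and is supported on $\cN_{i/k}$. In particular $P_{i/k} \cdot \Theta = 0$.
This divisor has non-negative degree on $F$, so its $H^2$ vanishes by Serre duality.
Riemann--Roch therefore gives, uniformly in $i$,
\begin{equation*}
h^0(kL - i\Sigma) \geq \frac{k^2}{2} P_{i/k}^2 + \frac k2\, b(i/k) - O(1).
\end{equation*}
Write $I = \int_0^1 a = L^2/2$ and $\bar x = I^{-1}\int_0^1 x\,a\,dx$.
The function $P_x^2$ has Lipschitz derivative and $b$ is Lipschitz. So the trapezoidal rule and \eqref{degrees} yield
\begin{equation*}
\begin{split}
w_k &\geq k^3 I \bar x + \frac{k^2}{2}\Big( \int_0^1 b - I \Big) - O(k) \\
&= k^3 I \bar x + \frac{k^2}{2}\Big( a(1) + \int_0^1 x(\chi - \Delta)\,dx \Big) - O(k).
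\end{split}
\end{equation*}
The leading coefficient is exact, because $L - x\Sigma$ has volume $P_x^2$.
Since $h^0(kL) = k^2 I + k\,b(0)/2 + O(1)$, we obtain
\begin{equation*}
-I \cdot \DF \geq a(1) + \int_0^1 x(\chi - \Delta)\,dx - \bar x \Big( a(0) + a(1) + \chi - \int_0^1 \Delta \Big).
\end{equation*}
Integration by parts gives $\int_0^1 (x-\frac12)\,a\,dx = \frac12\int_0^1 x(1-x)\,r\,dx$, that is, $\bar x = \frac12 + \kappa$.
Substituting this and $a(1)-a(0) = \int_0^1 r$ gives \eqref{formula}.
\end{proof}

\section{Singular fibres}

In this section we estimate the contribution of each singular fibre to \eqref{formula}.
We fix one fibre and drop the index $j$ for the moment.

Write $E \leq E'$ if $E$ lies on the path from the root $E^0$ to $E'$ in the dual tree.
For $E \neq E^0$, let $E^-$ be the component which precedes $E$.
We give the edge between $E^-$ and $E$ the length $1/(m_{E^-}m_E)$, and we let $\ell(E)$ be the distance from $E^0$ to $E$.
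The functions $\ell$ and $\alpha$ are variants of the skewness and thinness of Favre--Jonsson \cite{FJ}.
We call the fibre tame if its ends are reduced.

\begin{lem}\label{thin}
Every component satisfies $\alpha(E) \geq \ell(E) + 1 - 1/m_E$.
If the fibre is tame, then equality holds, no free point of a non-reduced component is blown up in $X \to Y_0$, and every non-reduced component meets exactly two others.
\end{lem}
\begin{proof}
Put $\beta(E) = \alpha(E) - 1 + 1/m_E$, so that $m_E(\beta(E)+1)$ is the log discrepancy of $E$ over $Y_0$.
Both $\beta$ and $\ell$ vanish at the root, and a blow-up does not change them on the existing components.
If we blow up a free point of a component of multiplicity $m$, their values on the new component are larger by $1/m$ and $1/m^2$ respectively.
If we blow up a node, each new value is the mean of the two adjacent values, weighted by the multiplicities.
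Hence $\beta \geq \ell$, with equality if free points are only blown up on reduced components.

Blowing up a free point of a non-reduced component creates a non-reduced end, and after any further blow-up there is still one.
So this never happens in a tame fibre.
There every non-reduced component is created at a node and keeps exactly two neighbours.
\end{proof}

Let $\cN$ be a proper subset of the components, and put $\nu^+(E) = \sum_{E' \geq E} \nu(E')$.
The next lemma says that $u$ is the potential of a unit current entering at the root, when the edges have resistance equal to their length and the components outside $\cN$ are grounded.

\begin{lem}\label{ohm}
If $B \leq E$ and $E \notin \cN$, then
\begin{equation}\label{potential}
u(B) = \sum_{B < E' \leq E} \nu^+(E')\, \big( \ell(E') - \ell(E'^-) \big).
\end{equation}
In particular $\ell(\cN) \leq \ell(E)$, with equality if $\nu$ is concentrated at $E$.
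\end{lem}
\begin{proof}
Since $F \cdot E' = 0$ for every component $E'$, the definition of $\nu$ reads
\begin{equation*}
\nu(E') = \Sigma \cdot E' + \sum_{E''} m_{E'} m_{E''} \big(u(E'') - u(E')\big),
\end{equation*}
where $E''$ runs over the neighbours of $E'$.
Fix $E' \neq E^0$ and add these identities over all the components which are $\geq E'$. This gives
\begin{equation*}
\nu^+(E') = m_{E'} m_{E'^-} \big( u(E'^-) - u(E') \big).
\end{equation*}
Summing along the path from $B$ to $E$ and using $u(E)=0$ proves \eqref{potential}.
For the last assertion take $B = E^0$ and note that $0 \leq \nu^+ \leq 1$.
\end{proof}

Averaging over $\nu$ and using Lemma \ref{thin}, we get
\begin{equation}\label{average}
\ell(\cN) \leq \sum_E \nu(E)\ell(E) \leq \alpha(\cN).
\end{equation}
We now attach two numbers to the fibre:
\begin{equation*}
h = \max_{m_E = 1} \ell(E), \qquad
h^* = \max_{\cN \subset \cN'} \Big( \ell(\cN) + \frac{\alpha(\cN') - \alpha(\cN)}{2} \Big),
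\end{equation*}
where $\cN$ and $\cN'$ are proper subsets of the components, possibly equal.
Clearly $h^* \geq \ell(\cN)$ for every $\cN$.
If $\cN$ consists of all the components except $E$, then $\ell(\cN) = \ell(E)$. Hence $h^* \geq h$.
Also $h \geq 1$, because the first blow-up creates a reduced component at distance $1$ from the root.

\begin{prop}\label{tame}
If the fibre is tame, then $h$ is an integer and $h^* = h$.
\end{prop}
\begin{proof}
By Lemma \ref{thin}, $m_E\,\ell(E)$ is an integer for every $E$, so $h$ is an integer.
Every component precedes or equals a reduced end.
Therefore $\ell(E) \leq h$, with equality only if $E$ is a reduced end, and $\alpha(E) \leq h+1$.
Given $\cN \subset \cN'$, we have to prove that
\begin{equation}\label{goal}
2\ell(\cN) - \alpha(\cN) + \alpha(\cN') \leq 2h.
\end{equation}
If $\ell(\cN) = h$, Lemma \ref{ohm} shows that every $E \notin \cN$ has $\ell(E)=h$, and so $\alpha(E)=h$.
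Then $\alpha(\cN) = \alpha(\cN') = h$ and \eqref{goal} holds.

Suppose now that $\ell(\cN)<h$. As $\alpha(\cN') \leq h+1$, it is enough to show that
\begin{equation*}
2\ell(\cN) - \alpha(\cN) \leq h-1.
\end{equation*}
Let $\nu$ be the measure attached to $\cN$, and let $B$ be the largest component which is $\leq$ every element of its support.
By \eqref{potential}, $\ell(\cN) = \ell(B) + u(B)$.

If $B$ lies in the support, then $u(B)=0$, and \eqref{potential} forces $\nu$ to be concentrated at $B$.
In this case $\ell(B)<h$, hence $\ell(B) \leq h - 1/m_B$, and
\begin{equation*}
2\ell(\cN) - \alpha(\cN) = \ell(B) - 1 + 1/m_B \leq h-1.
\end{equation*}

Otherwise $B$ has at least two immediate successors $B_i$ with $\nu^+(B_i)>0$.
By Lemma \ref{thin}, $B$ is reduced. So $\ell(B)$ is an integer smaller than $h$.
For $E \geq B_i$ in the support of $\nu$, formula \eqref{potential} gives
\begin{equation*}
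u(B) \leq \nu^+(B_i)\,\big(\ell(E) - \ell(B)\big).
\end{equation*}
Multiply by $\nu(E)/\nu^+(B_i)$ and sum over $E$ and $i$. The result is
\begin{equation*}
2u(B) \leq \sum_E \nu(E)\ell(E) - \ell(B) \leq \alpha(\cN) - \ell(B).
\end{equation*}
Hence $2\ell(\cN) - \alpha(\cN) \leq \ell(B) \leq h-1$.
\end{proof}

\subsection{A bound for the Futaki invariant}

We now restore the index $j$.
If $Y$ is a model and $\cN$ is the set of components it contracts, then $\Sigma_\cN$ is the pull-back of $\Sigma_Y$.
So \eqref{numbers} and Lemma \ref{ohm} give the first of the formulae below, while the second is a definition:
\begin{equation}\label{sigmas}
\sigma(\Sigma) = \Sigma^2 + \sum_j h_j, \qquad \sigma^*(\Sigma) = \Sigma^2 + \sum_j h_j^*.
\end{equation}
We always have $\sigma \leq \sigma^*$. By Proposition \ref{tame}, $\sigma = \sigma^*$ for tame rulings.

\begin{prop}\label{bound}
Suppose that $n \geq 1$ and $\sigma^*(\Sigma) \leq 0$.
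Let $L$ be an ample $\mathbf Q$-divisor with $L \cdot F = 1$, and let $\delta$ be the smallest of the numbers $\frac12$ and $L \cdot E_j^0$.
Then \eqref{negative} holds, and the test configuration of Theorem \ref{futaki} satisfies
\begin{equation*}
-\frac{L^2}{2} \DF \geq \frac{\delta^3}{3} - \frac{\sigma^*(\Sigma)}{3} - \frac{\max(\chi,0)}{6}.
\end{equation*}
\end{prop}
\begin{proof}
Condition \eqref{negative} follows from \eqref{numbers} and $\ell_j(\cN) \leq h_j^*$.

We begin with the last term of \eqref{formula}.
Since $r \geq 0$ we have $\kappa \geq 0$, and by \eqref{average} we have $\Delta \geq 0$.
Concavity of $a$ gives $a(0)+a(1) \leq 2\int_0^1 a = L^2$, and so
\begin{equation*}
\kappa\,\big(a(0)+a(1)\big) \leq \int_0^1 x(1-x)\,r\,dx.
\end{equation*}
As $r$ is non-increasing, Chebyshev's inequality for the measure $(1-x)dx$ gives
\begin{equation*}
\int_0^1 x(1-x)\,r\,dx \leq \frac13 \int_0^1 (1-x)\,r\,dx \leq \frac13\int_0^1 a,
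\end{equation*}
that is, $\kappa \leq 1/6$. Therefore
\begin{equation}\label{reduced}
-\frac{L^2}{2}\DF \geq \int_0^1 \Big( \frac12 - x + x^2 \Big) r\,dx - \int_0^1 \Big(x - \frac12\Big)\Delta\,dx - \frac{\max(\chi,0)}{6}.
\end{equation}

Put $r_j(x) = h_j^* - \ell_j(\cN_x) \geq 0$ and $\alpha_j(x) = \alpha_j(\cN_x)$. Then
\begin{equation*}
r = -\sigma^*(\Sigma) + \sum_j r_j, \qquad \Delta = \sum_j (\alpha_j + r_j - h_j^*).
\end{equation*}
The two integrals in \eqref{reduced} thus contribute $-\sigma^*(\Sigma)/3 + \sum_j \Phi_j$, where
\begin{equation*}
\Phi_j = \int_0^1 (1-x)^2\, r_j\,dx - \int_0^{1/2} \Big(\frac12 - x\Big)\big( \alpha_j(1-x) - \alpha_j(x) \big)\,dx.
\end{equation*}
For $x \leq \frac12$ we have $\cN_x \subset \cN_{1-x}$.
By the definition of $h_j^*$ it follows that $\alpha_j(1-x) - \alpha_j(x) \leq 2r_j(x)$. Hence
\begin{equation*}
\Phi_j \geq \int_0^{1/2} \big( (1-x)^2 - (1-2x) \big)\, r_j\,dx = \int_0^{1/2} x^2\, r_j\,dx.
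\end{equation*}
For $x<\delta$ the set $\cN_x$ is empty, so $r_j(x) = h_j^* \geq 1$. Thus $\Phi_j \geq \delta^3/3$.
\end{proof}

\section{Constant scalar curvature K\"ahler surfaces}\label{sec:csck}

We can now prove the results announced in the introduction.
All the surfaces below are rational or ruled, so $h^{2,0}=0$.
We write $s(\omega)$ for the scalar curvature of $\omega$ and $\bar s$ for its mean value.
We start with non-existence.

\begin{thm}\label{nonex}
Let $f : X \to C$ be a ruling with at least one singular fibre.
Suppose that some section satisfies $\sigma^*(\Sigma) \leq 0$ if $g \geq 1$, or $\sigma^*(\Sigma) \leq -1$ if $g=0$.
Then $(X,L)$ is K-unstable for every ample $L$, and no K\"ahler class of $X$ contains a cscK metric.
\end{thm}
\begin{proof}
Scale $L$ so that $L \cdot F = 1$. Proposition \ref{bound} gives $-\DF \geq 2\delta^3/(3L^2)>0$, which is the first assertion.

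For the second we use Donaldson's lower bound on the Calabi functional \cite{Do}.
It states that, for any K\"ahler form $\omega$ in the class of $L$ and any test configuration, the root mean square of $s(\omega) - \bar s$ is at least $-c\DF/\varsigma$.
Here $c>0$ depends only on normalizations, and $\varsigma$ is the limit of the standard deviation of the weights on $H^0(kL)$, divided by $k$.
In our case $\varsigma \leq 1$.

Suppose that $\omega$ is cscK, scaled so that $[\omega] \cdot F = 1$.
Since $h^{2,0}=0$, it is the smooth limit of K\"ahler forms $\omega_i$ in the classes of ample $\mathbf Q$-divisors $L_i$ with $L_i \cdot F = 1$.
Then $s(\omega_i) - \bar s$ tends to zero uniformly, while the corresponding numbers $\delta_i$ and $L_i^2$ have positive limits.
This contradicts Donaldson's bound.
\end{proof}

Over $\PP^1$ the case $\sigma(\Sigma)=0$ is not covered by this theorem.
For tame rulings it is handled by the theorem of Matsushima--Lichnerowicz \cite{Lich}, according to which $\Aut^0(X)$ is reductive when the rational surface $X$ has a cscK metric.

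\begin{prop}\label{unipotent}
Let $f : X \to \PP^1$ be a tame ruling with at least one singular fibre.
If $\sigma(\Sigma) \leq 0$ for some section, then $\Aut^0(X)$ is not reductive.
\end{prop}
\begin{proof}
By \eqref{sigmas}, $e = -\Sigma^2 \geq \sum_j h_j \geq 1$.
So $Y_0$ is the Hirzebruch surface $\mathbf F_e$, and the complement of $\Sigma$ in it is the total space of $\mathcal O(e)$.
Choose a non-zero section $\psi$ of $\mathcal O(e)$ which vanishes to order at least $h_j$ at $f(F_j)$, for every $j$.
We claim that the translations $y \mapsto y + t\psi$, $t \in \CC$, lift to $X$.

By Lemma \ref{thin}, $X \to Y_0$ is a composition of blow-ups at nodes and at free points of reduced components. It suffices to see that each centre is fixed.
Nodes are fixed because the group is connected.
Let $z$ be a coordinate on $\PP^1$ centred at $f(F_j)$.
By induction on $l$, the free points of a reduced component $E$ with $\ell(E)=l$, other than its intersection with $\Sigma$, lie in a chart with coordinates $z$ and $y_E = (y - c(z))/z^l$, where $c$ is a polynomial.
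In this chart the action is $y_E \mapsto y_E + t\psi/z^l$.
If a free point of $E$ is blown up, then $l+1 \leq h_j$. So $\psi/z^l$ vanishes at $z=0$ and the point is fixed. This proves the claim.

The group $\Aut^0(X)$ descends to a subgroup of $\Aut(\mathbf F_e)$, in which the translations form a normal unipotent subgroup.
We have shown that it meets this subgroup non-trivially.
\end{proof}

We turn to existence.
Let $\Aut_r(Y)$ be the connected group generated by the holomorphic vector fields with zeros on $Y$, and let $T \subset \Aut_r(Y)$ be a maximal compact torus.
We view the Futaki invariant as a function $\Fut_Y$ from the K\"ahler cone to $\mathfrak t^*$. An extremal metric is cscK exactly when $\Fut_Y$ vanishes on its class.
Our input is the following special case of \cite[Corollary B]{BJT}, which extends a theorem of Arezzo--Pacard--Singer \cite{APS}.

\begin{thm}[Boucksom--Jonsson--Trusiani]\label{bjt}
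Let $\Omega$ be a K\"ahler class on $Y$ containing an extremal metric.
Let $\varpi : \hat Y \to Y$ be the blow-up of distinct $T$-fixed points $p_1,\dots,p_l$, with exceptional curves $E_i$.
If $\Omega'$ is close enough to $\Omega$ and all $\varepsilon_i>0$ are small enough, then $\varpi^*\Omega' - \sum_i \varepsilon_i [E_i]$ contains an extremal metric.
\end{thm}

In \cite{BJT} this is stated for sequences of $T$-invariant K\"ahler forms $\omega_k$ which converge smoothly to $\varpi^*\omega$, with $\omega \in \Omega$, and satisfy $\omega_k \geq (1-o(1))\varpi^*\omega$.
Every sequence of the classes above with $(\Omega',\varepsilon) \to (\Omega,0)$ is eventually represented by such forms, so the two formulations agree.

The group $\Aut_r(\hat Y)$ is the identity component of the stabilizer of the points $p_i$, and $T$ is maximal in it.
The Futaki invariant and the mean scalar curvature of the class in Theorem \ref{bjt} are quotients of polynomials in $(\Omega',\varepsilon)$ by powers of the volume. In particular they are smooth across $\varepsilon=0$.
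There $\bar s$ reduces to $\bar s(\Omega')$, and the Futaki invariant has the expansion
\begin{equation}\label{expansion}
\Fut_{\hat Y}(\Omega',\varepsilon) = \Fut_Y(\Omega') + c \sum_i \varepsilon_i\, \mu_{\Omega'}(p_i) + O(|\varepsilon|^2),
\end{equation}
see \cite{St,Sz,ADVM}. Here $c \neq 0$ is a universal constant and $\mu_{\Omega'}$ is the moment map of $T$ with mean value zero.

We say that a K\"ahler class $\Omega$ on $Y$ is \emph{regular} if
\begin{itemize}
\item it contains a cscK metric;
\item $\Aut_r(Y)$ is the complexified torus $T_\CC$, possibly trivial;
\item the map $(\Fut_Y, \bar s)$, with values in $\mathfrak t^* \oplus \mathbf R$, is a submersion at $\Omega$.
\end{itemize}
This is the non-degeneracy condition of LeBrun--Simanca \cite{LSim}, with $\bar s$ added so that we can keep the value of the scalar curvature fixed.
The next lemma is their deformation theorem in this form.

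\begin{lem}\label{deform}
Let $Z_t$ be a smooth projective family of ruled surfaces over a disc.
If $Z_0$ has a regular class with $\bar s = s_0$, then $Z_t$ has a K\"ahler metric of constant scalar curvature $s_0$ for all small $t$.
\end{lem}
\begin{proof}
Extend the cscK form $\omega_0$ to a smooth family $\omega_t$ of K\"ahler forms.
For $\gamma \in H^2(Z_0,\mathbf R)$, let $\gamma_t$ be its $\omega_t$-harmonic representative. It has type $(1,1)$ since $h^{2,0}=0$.
Consider
\begin{equation*}
(t,\gamma,\varphi) \longmapsto s(\omega_t + \gamma_t + dd^c_t\varphi)
\end{equation*}
for $\varphi \in C^{4,1/2}$, with values in $C^{0,1/2}$.
At the origin its derivative in $\varphi$ is a non-zero multiple of the Lichnerowicz operator.
The image of this operator is the orthogonal complement of the constants and the Hamiltonians of $\mathfrak t$.
Let $\dot s$ be the derivative in a direction $\gamma$.
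Its mean value is $d\bar s(\gamma)$. Since $s(\omega_0)$ is constant, its integrals against the normalized Hamiltonians are the components of $d\Fut(\gamma)$.
By regularity, the derivative in $(\gamma,\varphi)$ is therefore onto.
The implicit function theorem and elliptic regularity conclude the proof.
\end{proof}

\begin{lem}\label{blowup}
\begin{enumerate}
\item If $Y$ has a regular class with $\bar s = s_0$, then so does its blow-up at a $T$-fixed point.
\item Suppose that every K\"ahler class of $Y$ contains a cscK metric, and let $\Omega$ be a class with $\bar s = s_0$ and $d\bar s \neq 0$.
Let $p_1,\dots,p_l$ be distinct points whose stabilizer in $\Aut_r(Y)$ has identity component $T_\CC$.
If the vectors $\mu_\Omega(p_i)$ span $\mathfrak t^*$ and have sum zero, then the blow-up at these points has a regular class with $\bar s = s_0$.
\end{enumerate}
\end{lem}
\begin{proof}
In both cases $\Aut_r(\hat Y) = T_\CC$.
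By Theorem \ref{bjt} it is enough to find $(\Omega',\varepsilon)$ arbitrarily close to $(\Omega,0)$, with all $\varepsilon_i>0$, at which $(\Fut_{\hat Y},\bar s)$ is a submersion and takes the value $(0,s_0)$.

In the first case let $\Omega$ be the regular class. The map $(\Fut_{\hat Y},\bar s)$ restricts to $(\Fut_Y,\bar s)$ at $\varepsilon=0$, so the implicit function theorem applies.

In the second case $\Fut_Y$ vanishes identically. Write $\varepsilon_i = t\theta_i$.
By \eqref{expansion}, the map $(t^{-1}\Fut_{\hat Y}, \bar s)$ extends smoothly to $t=0$, where it is
\begin{equation*}
(\Omega',\theta) \longmapsto \Big( c\sum_i \theta_i\,\mu_{\Omega'}(p_i),\ \bar s(\Omega') \Big).
\end{equation*}
At $\Omega'=\Omega$ and $\theta=(1,\dots,1)$ this is a submersion with value $(0,s_0)$.
Hence the same holds at a nearby point for each small $t>0$.
For fixed $t>0$ the variables $(\Omega',\theta)$ are coordinates on $H^{1,1}(\hat Y,\mathbf R)$, and we are done.
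\end{proof}

Together the two lemmas allow us to blow up points which are not fixed, including infinitely near ones.

\begin{prop}\label{propagate}
Let $\mathcal Z \to \CC$ be a smooth projective family of ruled surfaces, with a $\CC^*$-action covering the standard one.
Suppose that $Z_0$ has a regular class with $\bar s = s_0$, and that $\CC^*$ acts on $Z_0$ through a subgroup $\Lambda \subset T_\CC$.
Suppose also that $\Lambda$ and $T$ have the same fixed points on every surface obtained from $Z_0$ by fewer than $N$ successive blow-ups at $T$-fixed points.
Then every surface obtained from $Z_1$ by $N$ successive blow-ups has a K\"ahler metric of constant scalar curvature $s_0$.
\end{prop}
\begin{proof}
All the fibres $Z_t$ with $t \neq 0$ are isomorphic, so the case $N=0$ is Lemma \ref{deform}.
For $N \geq 1$, let $p \in Z_1$ be the first centre.
The closure of its orbit is a section of $\mathcal Z \to \CC$. It meets $Z_0$ in a point fixed by $\Lambda$, and hence by $T$.
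Blowing up this section gives a smooth equivariant family whose fibre over $1$ is the blow-up of $Z_1$ at $p$.
By Lemma \ref{blowup}, the new family satisfies the hypotheses with $N-1$ in place of $N$.
\end{proof}

Neither of the two existence theorems which follow assumes tameness.

\begin{thm}\label{exgenus}
Let $f : X \to C$ be a ruling with $g \geq 1$ and at least one singular fibre. Suppose that $\sigma(\Sigma)>0$ for every section.
Then $X$ has a cscK metric of positive scalar curvature.
If $g \geq 2$, it also has cscK metrics of zero and of negative scalar curvature.
\end{thm}
\begin{proof}
By the theorem of Narasimhan--Seshadri \cite{NS}, every K\"ahler class on the projectivization of a polystable bundle contains a metric which is locally a product of two metrics of constant curvature.
Its scalar curvature is a fixed positive multiple of $2/A + \chi/A'$, where $A$ and $A'$ are the areas of the fibre and of the base.
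So $d\bar s$ never vanishes. Moreover $\bar s$ takes every positive value, and every real value if $g \geq 2$.
Fix one such value $s_0$, and consider the two alternatives of Lemma \ref{cases}.

Suppose first that a model $Y$ comes from a stable bundle.
Since $g \geq 1$, vector fields with zeros are tangent to the fibres, and by stability they vanish.
Thus $Y$ has a regular class with $\bar s = s_0$ and $T$ trivial.
Proposition \ref{propagate} applies to the product family $Y \times \CC$.

Suppose now that $X$ dominates the blow-up of $Y$ at $q \in \Sigma_Y$ and $p \notin \Sigma_Y$, where $\Sigma_Y^2=0$.
The complement of $\Sigma_Y$ is an affine line bundle over $C$, with transition maps $y_i = g_{ik}y_k + \psi_{ik}$. The cocycle $g_{ik}$ defines a line bundle $M$ of degree zero.
The transition maps $y_i = g_{ik}y_k + t\psi_{ik}$ define a family of $\PP^1$-bundles, on which $\CC^*$ acts by $(y,t) \mapsto (\tau y,\tau t)$.
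Its fibre over $1$ is $Y$, and its central fibre is the polystable surface $W = \PP(M \oplus \mathcal O)$.
The orbit of $p$ tends to a point $p_0$ of the zero section of $W$, and the orbit of $q$ tends to a point $q_0$ of the section at infinity.
Let $\mathcal Z$ be the blow-up of the closures of these two orbits.

The group $\Aut_r(W)$ is $\CC^*$ if $M$ is non-trivial, and $PGL(2,\CC)$ otherwise.
In either case the stabilizer of $p_0$ and $q_0$ is the group $T_\CC = \CC^*$ which scales the fibres.
For a locally product metric, the normalized moment map takes opposite non-zero values on the two fixed sections.
By Lemma \ref{blowup}, $Z_0$ has a regular class with $\bar s = s_0$.
Since $\Lambda = T_\CC$, Proposition \ref{propagate} applies.
\end{proof}

\begin{thm}\label{exrational}
The surface $dP_6$ and all its iterated blow-ups have cscK metrics of positive scalar curvature.
If a ruling $f : X \to \PP^1$ has at least two singular fibres and $\sigma(\Sigma)>0$ for every section, then $X$ is one of these surfaces.
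\end{thm}
\begin{proof}
The second part of Lemma \ref{blowup}, applied to the three coordinate points of $\PP^2$, gives a regular class on $dP_6$ with $\bar s>0$.
Fix $N$. Only finitely many toric surfaces arise from $dP_6$ by fewer than $N$ blow-ups at fixed points.
On them, the points not fixed by $T$ have finitely many different stabilizers, each of dimension at most one.
Choose a one-parameter subgroup $\Lambda$ contained in none of these, and apply Proposition \ref{propagate} to $dP_6 \times \CC$ with the diagonal action.

For the second assertion, recall that $dP_6$ is also the blow-up of $\PP^1\times\PP^1$ at two points which differ in both coordinates.
There are no stable bundles of rank two on $\PP^1$, so the second alternative of Lemma \ref{cases} holds.
As $\Sigma_Y^2=0$, we have $Y = \PP^1\times\PP^1$, with $f$ the first projection, and $p$ and $q$ have different second coordinates.
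If $f(p) \neq f(q)$ we are done.
Otherwise there is a point in another fibre over which $X \to Y$ is not an isomorphism. It differs in both coordinates from $p$ or from $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly 2 implies 1.
If $g \geq 1$, then 1 implies 3 by Theorem \ref{nonex}, because $\sigma = \sigma^*$.
Theorem \ref{exgenus} shows that 3 implies 2, and it also provides the scalar-flat metrics when $g \geq 2$.
If $g=0$, then 1 implies that $\Aut^0(X)$ is reductive, which implies 3 by Proposition \ref{unipotent}.
By Theorem \ref{exrational}, 3 implies that $X$ dominates $dP_6$, and this implies 2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Let $f : Y \to C$ be a $\PP^1$-bundle. The induced ruling of $X$ has reduced fibres, so it is tame.
Its models are obtained from $Y$ by elementary transformations at points of $S$, at most one in each fibre.
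Hence the strict transform of a section $\Sigma$ has $\sigma = \Sigma^2 + \# f(S \setminus \Sigma)$.
For $g \geq 1$ we can now apply Theorem \ref{main}.
For $Y = \mathbf F_e$ with $e \geq 1$, the condition is necessary by Proposition \ref{unipotent}.
Applied to the negative section it forces at least two singular fibres, so it is sufficient by Theorem \ref{exrational}.

Let $Y = \PP^1\times\PP^1$. If $S$ lies in a fibre of one projection, that fibre is a section of the other projection with $\sigma = 0$.
If not, two points of $S$ differ in both coordinates, and $X$ dominates $dP_6$.

Let $Y = \PP^2$. If $S$ is not contained in a line, $X$ dominates $dP_6$.
Otherwise $X$ is $\mathbf F_1$ or its blow-up at points of a single fibre. Then $X$ has no cscK metric, by \cite{AT} or by the case already treated.
\end{proof}

\begin{cor}\label{toric}
For a smooth compact toric surface $X$ the following are equivalent: $X$ has a cscK metric; $\Aut^0(X)$ is reductive; $X$ is $\PP^2$, $\PP^1\times\PP^1$, $dP_6$ or an iterated blow-up of $dP_6$.
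\end{cor}
\begin{proof}
The statement is classical for $\PP^2$ and $\mathbf F_e$, so assume that $X$ has Picard number at least three.
The torus is connected, so it preserves every ruling of $X$.
The singular fibres are therefore chains whose ends meet the two invariant sections, and every ruling is tame.
By Theorem \ref{main} it remains to find a ruling with two singular fibres, under the assumption that $\Aut^0(X)$ is reductive.
By Proposition \ref{unipotent} and Lemma \ref{cases}, $X$ then dominates the blow-up of $\PP^1\times\PP^1$ at two distinct points. One of the two projections separates these points.
\end{proof}

We finish with two surfaces whose rulings are not tame.
The first shows that the obstruction of Theorem \ref{nonex} goes beyond automorphisms, even for rational surfaces.

\begin{thm}\label{example}
There is a smooth rational surface with no non-zero holomorphic vector field which is K-unstable for every polarization and has no extremal metric in any K\"ahler class.
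\end{thm}
\begin{proof}
Take $\mathbf F_7$, with negative section $\Sigma$ and affine coordinates $(z,y)$, where $z$ is a coordinate on the base.
For each of four distinct values $z_j$, blow up four infinitely near points along the curve $z - z_j = y^2$, starting at $(z_j,0)$. Call the resulting surface $X$.
Each singular fibre consists of the root $E^0$ and of the exceptional curves $E^1,\dots,E^4$, with the following invariants.
\begin{equation*}
\begin{array}{c|ccccc}
 & E^0 & E^1 & E^2 & E^3 & E^4 \\ \hline
m & 1 & 1 & 2 & 2 & 2 \\
\ell & 0 & 1 & 1/2 & 3/4 & 1 \\
\alpha & 0 & 1 & 1 & 3/2 & 2
\end{array}
\end{equation*}
On every component $2\ell - \alpha \leq 1$ and $\alpha \leq 2$. By \eqref{average} this gives $h_j^* \leq 3/2$.
Hence $\sigma^*(\Sigma) \leq -7+6 = -1$, and Theorem \ref{nonex} applies.

A holomorphic vector field on $X$ descends to $\mathbf F_7$, and then to a field on the base vanishing at four points.
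So it has the form $(\lambda y + \psi(z))\partial_y$, with $\deg\psi \leq 7$.
It must preserve the ideal $(z - z_j - y^2,\, y^4)$ of each cluster of points.
Modulo this ideal, it sends $z - z_j - y^2$ to
\begin{equation*}
-2\big( \psi(z_j)\,y + \lambda y^2 + \psi'(z_j)\,y^3 \big).
\end{equation*}
Thus $\lambda=0$ and $\psi$ has four double zeros, so the field vanishes.
An extremal metric on $X$ would therefore be cscK, and there is none.
\end{proof}

The second surface shows that the implication $1 \implies 3$ of Theorem \ref{main} can fail without tameness.
On $\mathbf F_1$, with negative section $\Sigma$, blow up three infinitely near points along $z=y^2$ to get curves $E^1,E^2,E^3$ as above.
Then blow up two free points of $E^3$, and one free point on each of the two new curves.
The only reduced components of the singular fibre are $E^0$ and $E^1$, so $\sigma(\Sigma)=0$.
On the other hand, we can blow down $\Sigma, E^0, E^2, E^1, E^3$ in this order.
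The result has Picard number four, and the remaining exceptional curves form a chain of four $(-1)$-curves.
Blowing down the two ends of the chain gives $\PP^1\times\PP^1$, and their images differ in both coordinates.
So the surface dominates $dP_6$, and by Theorem \ref{exrational} it has a cscK metric.
By the same theorem it still has one after we blow up a point of a smooth fibre lying on $\Sigma$, which creates a second singular fibre and leaves $\sigma(\Sigma)=0$.

\end{document}
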